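\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\ddd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}
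\numberwithin{equation}{section}

\begin{document}

\title[Reconstruction of variations of Hodge structures]
{Jets of period maps and a reconstruction theorem for variations
of Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sufficiently ample hypersurfaces in a projective manifold $Y$ of
dimension at least three, and the cyclic covers branched along them,
carry variations of Hodge structures. These are compared with arbitrary
local solutions of Griffiths transversality. If the deformations are
unobstructed, the geometric variation is the only solution with its
finite jet at one point. Under conditions on a few Hodge numbers of $Y$
it is rigid, and its tangent space at a general point admits, up to
translation, only one other solution, the nilpotent orbit.
This solves the local Schottky problem for these families.
\end{abstract}

\maketitle

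\section{Introduction}\label{s1}

\noindent
Let $M$ be a complex manifold. A {\it variation of filtrations} on $M$
is a flat bundle with a filtration by holomorphic subbundles which
satisfies Griffiths transversality. In a suitable local frame it is a
matrix valued one-form $\vartheta$ which shifts a grading by one and
satisfies $\ddd\vartheta=0$ and $\vartheta\wedge\vartheta=0$.
Together with a pairing and an opposite filtration, this is a Frobenius
type structure with ${\mathcal U}=0$ in the sense of Hertling and Manin
\cite[Lemma 5.1]{HM}. Such structures are the initial data of
B-model Frobenius manifolds.

The purpose of reconstruction theorems is to recognize a structure from
a small part of it. The model is Dubrovin's theorem, by which finitely
many numbers determine a Frobenius manifold near a point where $E\circ$
has simple spectrum \cite[Lecture 3]{Du}. B-models have no such points.
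Hertling and Manin reconstruct them, under a generation condition, from a
whole germ of a variation \cite[Theorem 5.5]{HM}. This germ is an
infinite amount of data, and abstract germs can depend on arbitrary
functions \cite[Example 5.6]{HM}, even if the tangent space is
prescribed \cite{CT}.

Two questions remain. Do finitely many numbers suffice for a variation
which comes from geometry? And how can one tell that an abstract germ
comes from a given family of varieties? The second is the local Schottky
problem, one of the motives for the theory of infinitesimal variations
of Hodge structures \cite{CGGH}.

The main result of this paper (theorem \ref{t2.3}) answers both questions
for sufficiently ample hypersurfaces $X$ in a projective manifold $Y$ of
dimension $n\geq 3$, and for the cyclic covers of $Y$ branched along $X$.
The manifold $Y$ is arbitrary, as long as $(Y,X)$ has unobstructed
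deformations. The $(n+2)$-jet of the period image at one point determines
it among {\it all} solutions of Griffiths transversality.

Suppose in addition that $b_1(Y)=0$ and, in the case of the hypersurfaces
themselves, that $H^{n,0}(Y)=H^{n-1,1}_{prim}(Y)=0$. Then the germ of the
period image is rigid. If $X$ is general, an abstract germ with the same
tangent space is either a nilpotent orbit or the variation of the
deformations of $(Y,X)$. So linear algebra at one point, together with
transversality, forces geometric origin. The abstract germ is not assumed
to have a polarization, a lattice or a global extension.

The closest earlier results are the following. Carlson and Donagi
\cite{CD}\cite{Ca} showed that hypersurface variations cannot be enlarged.
Allaud \cite{Al} showed that their tangent spaces are special.
Local rigidity theorems are known for variations of maximal dimension
(Mayer \cite{Ma}) and for the canonical variations over tube domains
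(Robles \cite{Ro}). Torelli theorems \cite{Do}\cite{Gr1}\cite{V2} compare
two variations which are both geometric, and \cite{DSS} treats global
deformations of period maps.

Chapter \ref{s3} presents the variation as a twisted de Rham complex on
the cone over $Y$. This is the description of Griffiths \cite{Gri}, in the
form given to it by Green \cite{Gr1}. Chapter \ref{s4} contains the main
step (theorem \ref{t4.1}): the infinitesimal deformations of this complex
are given by differential operators of first order which are {\it local
on $Y$}. The proof is a Koszul computation on $Y\times Y$, related to
Donagi's symmetrizer lemma \cite{Do} and to Nori's connectivity theorem
\cite{No}. In chapter \ref{s5} the cohomology of the local operators is
computed by Cartan's formula. Chapter \ref{s6} returns to the nonlinear
problem, by an induction modelled on \cite[Lemma 2.9]{HM}.

The bound on the ampleness is not made explicit. In particular the
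theorem does not cover the Calabi--Yau hypersurfaces of
\cite[ch.~6]{HM}.

\bigskip
\noindent
{\bf Index of notations.}\\
Horizontal germ, translate, nilpotent orbit: def. \ref{t2.1}.\\
$\Def(H)$: def. \ref{t2.2}. Condition (C): before theorem \ref{t2.3}.\\
$\RR(K,K')$, $\Def(K,K')$: def. \ref{t3.1}.\\
$H^\flat$, the degree $\rho$, the complexes $\CC$, $P$, $Q$: chapter \ref{s3}.\\
The sheaf $\GG$ of local operators: \eqref{4.1}.

\section{Horizontal germs and the reconstruction theorem}\label{s2}

\noindent
Fix a graded vector space $H_0=\bigoplus_{w=0}^\ell E_w$. We call $w$ the
{\it weight} and use the increasing filtration
$F_w=\bigoplus_{v\leq w}E_v$. Let $\End_w\subset\End(H_0)$ be the space of
maps which raise the weight by $w$. Let $\check D$ be the manifold of all
flags of the type of $F_\bullet$, with base point $F_\bullet$.

A germ of a map $\varphi:(M,0)\to(\check D,F_\bullet)$ can be written
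uniquely as $N(t)F_\bullet$ with $N(t)\in 1+\bigoplus_{w>0}\End_w$.
Griffiths transversality means
\begin{equation}\label{2.1}
\vartheta:=N^{-1}\ddd N\in\Omega^1_M\otimes\End_1 .
\end{equation}
The corresponding variation is $H=\OO_M\otimes H_0$ with the constant
filtration and the connection $\nabla=\ddd+\vartheta$. The components of
the Higgs field $\vartheta$ commute.

\begin{definition}\label{t2.1}
A map with \eqref{2.1} is {\it horizontal}. A {\it horizontal germ} is a
germ of a submanifold $Z\subset(\check D,F_\bullet)$ whose inclusion is
horizontal. Its tangent space is a commutative subspace
$T\subset \End_1$. A {\it translate} of $Z$ is a germ $gZ$, where
$g\in GL(H_0)$ fixes $F_\bullet$. The {\it nilpotent orbit} of $T$ is the
horizontal germ $Z_0=\exp(T)F_\bullet$.
\end{definition}

Translates carry isomorphic variations of filtrations.

\begin{definition}\label{t2.2}
An {\it infinitesimal deformation} of a germ $H$ of a variation is a
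section $s$ of $\End(H)/F_0$ with $\nabla s\in\Omega^1_M\otimes F_1\End(H)$.
Flat endomorphisms give examples, and so do the sections of
$\gr_1\End(H)$ which commute with the Higgs field. The quotient by these
two subspaces is $\Def(H)$.
\end{definition}

From now on $Y$ is a connected projective manifold of dimension $n\geq3$
with an ample line bundle $A$. For integers $0<j\leq d$ put
\[
L=A^d,\qquad V=H^0(Y,L),\qquad
j'=\begin{cases}d-j&\mbox{if }j<d,\\ d&\mbox{if }j=d.\end{cases}
\]
Let $f\in V$ have a smooth zero divisor $X$.

If $j<d$, put $\ell=n$ and
$H_0=\HH^n(Y,\Omega_Y^\bullet(\log X)\otimes A^{j-d})$. This is an
eigenspace in the middle cohomology of the $d$-fold cyclic cover branched
along $X$ \cite[\S3]{EV}. If $j=d$, put $\ell=n-1$ and let
$H_0\subset H^{n-1}(X,\C)$ be the vanishing cohomology. In both cases
$F_w=F^{\ell-w}$ is the Hodge filtration, graded by the Hodge
decomposition. We consider the condition
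\begin{list}{}{}
\item[(C)] $j<d$, or $H^{n,0}(Y)=H^{n-1,1}_{prim}(Y)=0$.
\end{list}

\begin{theorem}\label{t2.3}
(Reconstruction theorem)
There is a number $d_0=d_0(Y,A)$ with the following property. Suppose that
$j,j'\geq d_0$ and that the Kuranishi space of $(Y,X)$ is smooth. Then the
period map embeds it as a horizontal germ $Z$, with tangent space $T$,
and:

(a) A horizontal germ with the same $(n+2)$-jet as $Z$ equals $Z$.
If (C) holds, a horizontal germ with the same $2$-jet as $Z$ is a
translate of $Z$.

(b) The horizontal first order deformations of $Z$, modulo those induced
by $\End(H_0)$, form a space of finite dimension. If (C) holds, its
dimension is at most $b_1(Y)$.

(c) Suppose that (C) holds, that $b_1(Y)=0$, and that $X$ is general in
$|L|$. Then every horizontal germ with tangent space $T$ is a translate of
$Z$ or a translate of the nilpotent orbit $Z_0$.
\end{theorem}

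\begin{remarks}\label{t2.4}
(i) The Kuranishi space is smooth if $(Y,A)$ has unobstructed
deformations, because $H^1(Y,L)=0$. Thus all three parts apply to the
cyclic covers of any Fano manifold and of any simply connected
Calabi--Yau manifold. They apply to the hypersurfaces in any Fano
manifold with $h^{n-1,1}=0$.

(ii) If (C) holds and $b_1(Y)=0$, part (b) shows by induction that every
horizontal deformation of $Z$ over an Artin ring is induced by
$GL(H_0)$.

(iii) Surfaces in threefolds are included. For curves in surfaces one has
$\ell=1$, transversality is an empty condition, and no such theorem holds.
\end{remarks}

The proof occupies the remaining chapters. We enlarge $d_0$ finitely many
times without mention. Smoothness of the Kuranishi space is used only
in chapter \ref{s6}.

\section{Twisted de Rham complexes on the cone}\label{s3}

\noindent
Let $(M,0)$ be the germ of $V$ at $f$. Choose a basis $v_\alpha$ of $V$
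and put
\[
f_t=f+\sum t_\alpha v_\alpha,\qquad \theta=\sum v_\alpha\,\ddd t_\alpha .
\]
We treat two variations on $M$ at the same time, indexed by
$\eps\in\{0,1\}$. For $\eps=1$ the ring is $\OO=\C\{t\}$, and $H$ is the
geometric variation of the divisors $\{f_t=0\}$. For $\eps=0$ the ring is
$\OO=\C[t]$, and $H=H^\flat$ is obtained by replacing the Higgs field by
its value at $0$. This value is also written $\theta$; the proof of
lemma \ref{t3.2} justifies the notation.

We give $\ddd t_\alpha$ the weight $-1$. For $\eps=0$ all differentials
and maps below are homogeneous for the degree
\[
\rho=(\mbox{polynomial degree in }t)-(\mbox{weight}).
\]

\begin{definition}\label{t3.1}
A {\it filtered complex} is a bounded complex $K$ of $\OO$-modules with an
exhaustive increasing filtration, bounded below and with free graded
pieces, and with a flat connection which commutes with the differential
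and maps $F_w$ to $\Omega_M^1\otimes F_{w+1}$. For two of them put
$\RR(K,K')=\Omega_M^\bullet\otimes\Hom_\OO(K,K')$, with the total
differential and the filtration by weight, and
\[
\Def(K,K')=\coker\big(H^0\gr_1\RR(K,K')\to H^1F_0\RR(K,K')\big).
\]
\end{definition}

The filtration on $F_0\RR(K,K')$ is complete. A filtered
quasi-isomorphism in either variable induces quasi-isomorphisms on
$\gr_w\RR$ and $F_0\RR$. By the Poincar\'e lemma, $s\mapsto\nabla s$
identifies $\Def(H)$ with $\Def(H,H)$.

Let $\hat Y$ be the complement of the zero section in $A^{-1}$. Sections
of $A^a$ are functions of degree $a$ on $\hat Y$. The $\C^*$-invariant
vector fields form a bundle $\Sigma$ of rank $n+1$ on $Y$, which does not
depend on $d$. One has $\det\Sigma^\vee=K_Y$ and, since $X$ is smooth, the
exact sequences
\begin{gather}
0\to\Omega_Y^1\to\Sigma^\vee\to\OO_Y\to0,\label{3.1}\\
0\to\TT_Y(-\log X)\to\Sigma\stackrel{\ddd f}{\longrightarrow}L\to0.
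\label{3.2}
\end{gather}
Sheaves on $Y$ are taken in the Zariski topology and are tacitly tensored
with $\OO$. Consider the sheaf of forms on $\hat Y$
\[
\CC=\bigoplus_{k\in\Z}\bigoplus_{p=0}^{n+1}
A^{j+kd}\otimes\Lambda^p\Sigma^\vee .
\]
The summand $(k,p)$ has cohomological degree $p-n-1$ and weight
$k+n+1-p$. The differential and the connection are
\begin{equation}\label{3.3}
\eps\,\ddd+\ddd f_{\eps t}\wedge\qquad\mbox{and}\qquad\ddd_M+\theta ,
\end{equation}
where $\ddd$ is the exterior derivative on $\hat Y$. The differential of
$\gr\CC$ is $\ddd f_{\eps t}\wedge$, so $\gr\CC$ is acyclic by \eqref{3.2}.

Let $\CC_{>0}\subset\CC_{\geq0}$ be the subcomplexes with $j+kd>0$ and
with $j+kd\geq0$. They coincide if $j<d$. Put
$\CC_{<0}=\CC/\CC_{\geq0}$. Write $R\Gamma$ for the \v Cech complex of a
fixed cover by $n+1$ affine sets, and define
\[
P=\Gamma(Y,\CC_{>0}),\qquad Q=R\Gamma(\CC_{\geq0}),\qquad c:P\to Q .
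\]
The terms of $\CC_{>0}$ have no higher cohomology. Those of $\CC_{<0}$
have only $H^n$. It follows that $\gr_wP$ is a complex of finite free
modules in degrees $\leq0$, acyclic for $w>n$. It also follows that
$\gr_wQ$ is quasi-isomorphic to a complex of finite free modules in
degrees $\geq0$; it vanishes for $w<-1$.

\begin{lemma}\label{t3.2}
$P$ and $Q$ are strict, and their graded cohomology is free.
There are strict exact sequences
\[
0\to W\to H^0P\stackrel{p}{\to}H\to0,\qquad
0\to H\stackrel{i}{\to}H^0Q\to W'\to0
\]
with $H^0c=ip$. If $j<d$, then $W=W'=0$. If $j=d$, then $W$ and $W'$ are
constant with fiber $H^n_{prim}(Y)$. The summand $H^{n-q,q}_{prim}(Y)$ has
weight $q$ in $W$ and weight $q-1$ in $W'$.
\end{lemma}

{\it Proof.}
The case $\eps=0$ follows from the case $\eps=1$ by taking graded fibers
at $t=0$. So let $\eps=1$.

Let $a$ be the lowest power of $A$ which occurs in $\CC_{>0}$ or in
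$\CC_{\geq0}$. The forms $\ddd f_t\wedge\beta$ with
$\beta\in A^{a-d}\otimes\Lambda^\bullet\Sigma^\vee$ make up a subcomplex.
Its inclusion is a filtered quasi-isomorphism, because $\gr\CC$ is
acyclic. By \eqref{3.2}, restriction of $\beta$ to $\{f_t=1\}$ identifies
the subcomplex with
\[
\Omega^\bullet_Y(\log X)\otimes A^{a-d}\,[n],
\]
filtered by the degree of forms. The same holds for forms on
$\hat Y\times M$, so the connection is the Gau{\ss}--Manin connection.
This settles the case $j<d$, where the graded cohomology lies in
degree $0$.

For $j=d$ we find $H^\bullet P=H^{n+\bullet}(Y\setminus X)$ with
$F_w=F^{n-w}$, and $H^\bullet Q=H_c^{n+\bullet}(Y\setminus X)$ with
$F_w=F^{n-1-w}$. Strictness and freeness follow from \cite[3.2]{De} and
duality. The two sequences are the residue sequence and its dual.

It remains to identify $H^0c$. It is a map of local systems on the space
of all smooth divisors. The cone of $c$ is constant and computes
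$H^{n+1+\bullet}(\hat Y)$. So the cokernel of $H^0c$ is constant, of rank
$\dim H^{n+1}(\hat Y)=\dim H^n_{prim}(Y)$. The complex local system $H$ is
irreducible by the Picard--Lefschetz argument \cite[3.2.3]{V1}, and it has
rank $>1$. Hence the image of $H^0c$ contains $H$, and it equals $H$ by
comparing ranks. Then $H^0c$ kills $W$. By Schur's lemma it is a nonzero
multiple of $ip$, and we rescale $i$.
\hfill $\qed$

\bigskip
After replacing $Q$ by $\tau_{\geq0}Q$, the maps $p$ and $i$ are maps of
filtered complexes, and $c=ip$.

\begin{lemma}\label{t3.3}
The kernel of $H^1F_0\RR(H,H)\to H^1F_0\RR(P,Q)$, $x\mapsto ixp$, has
finite dimension. It vanishes if (C) holds. For $\eps=0$ it lies in the
degrees $\rho\leq n+1$.
\end{lemma}

{\it Proof.}
The map $H^1F_0\RR(H^0P,H^0Q)\to H^1F_0\RR(P,Q)$ is injective, since $P$
lies in degrees $\leq0$ and $Q$ in degrees $\geq0$. By the sequences of
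lemma \ref{t3.2}, the kernel is therefore built from subquotients of the
spaces of flat filtered maps $W\to H$ and $H^0P\to W'$. Such a map is
determined by its value at $0$, and all weights lie between $-1$ and $n$.
This gives the first and the last statement.

Suppose that (C) holds and $j=d$. The multiplication maps
$V\otimes H^0(K_Y\otimes L^k)\to H^0(K_Y\otimes L^{k+1})$ are onto for
$k\geq1$. So $F_0$ generates $H^0P$ and $H$ under the connection. As
$F_0W'=0$, every flat filtered map $H^0P\to W'$ vanishes. A flat filtered
map $W\to H$ gives flat sections of $F_{\ell-1}H$. They are orthogonal to
$F_0H$ for the intersection form, hence to all of $H$, hence zero.
\hfill $\qed$

\section{Deformations and local operators}\label{s4}

\noindent
Put $\Omega=\Lambda^\bullet\Sigma^\vee\otimes\Omega_M^\bullet$. Let $\Der$
be the sheaf of $\C^*$-invariant $\Omega_M^\bullet$-linear graded
derivations of the algebra of forms on $\hat Y\times M$. Choose locally a
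commuting frame $\sigma_0,\dots,\sigma_n$ of $\Sigma$, with dual frame
$\eta_0,\dots,\eta_n$. The contractions $\iota_\nu$ and the Lie derivatives
$\LL_\nu$ along $\sigma_\nu$ form an $\Omega$-basis of $\Der$. The sheaf
\begin{equation}\label{4.1}
\GG=\Omega\oplus(\Omega\otimes L)\oplus\Der
\end{equation}
acts on $\Omega_M^\bullet\otimes\CC$, the first two summands by
multiplication. It is a complex under the commutator with the sum of the
two operators \eqref{3.3}.

It is graded by weight, $\GG=\bigoplus_{w\leq1}\GG_w$, and $\GG_w$ lies in
the degrees $-w$ and $1-w$. We regard $\GG_w$ as $\gr_w\GG$, with the
differential $[\ddd f_{\eps t}\wedge+\,\theta,\ \cdot\ ]$. In particular
\begin{equation}\label{4.2}
\GG_1=[\Sigma\to L]\simeq\TT_Y(-\log X)[1],
\end{equation}
where $X$ stands for the divisor $\{f_{\eps t}=0\}$. Applying a cochain of
operators to a global section gives a filtered chain map
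\[
\alpha:R\Gamma(\GG)\to F_1\RR(P,Q).
\]

\begin{theorem}\label{t4.1}
The map $\alpha$ induces isomorphisms
\[
\HH^0(Y,\GG_1)\to H^0\gr_1\RR(P,Q),\qquad
\HH^1(Y,F_0\GG)\to H^1F_0\RR(P,Q).
\]
\end{theorem}

The proof needs one lemma on Koszul homology. Its method, Serre vanishing
along the diagonals in a power of $Y$, goes back to Green \cite{Gr2}. Put
\[
\KK=\ker(V\otimes\OO_Y\to\Sigma^\vee\otimes L,\ v\mapsto\ddd v).
\]
The map is onto, and the fiber of $\KK$ at $y$ consists of the sections
which vanish twice at $y$.

\begin{lemma}\label{t4.2}
Fix vector bundles $G,G'$ on $Y$ and $\mu\geq0$. For all sufficiently
large $a,a',d$ the following holds.

(a) $H^q(Y,\Lambda^\mu\KK\otimes G\otimes A^a)=0$ for $q>0$.

(b) Consider the Koszul complex of the operators
$v\otimes1-1\otimes v$, $v\in V$, with the terms
\[
\Lambda^iV\otimes\bigoplus_{k+k'=\mu-i,\ k,k'\geq0}
H^0(G\otimes A^{a+kd})\otimes H^0(G'\otimes A^{a'+k'd}).
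\]
Multiplication of sections maps its $i$-th homology to
\[
H^0(\Lambda^i\KK\otimes G\otimes G'\otimes A^{a+a'+(\mu-i)d}).
\]
This map is bijective for $i<\mu$ and surjective for $i=\mu\leq1$.
\end{lemma}

{\it Proof.}
A fixed coherent sheaf on a power of $Y$ has no higher cohomology after a
twist by large powers of $A$ on all factors \cite[Theorem 1.4.35]{La}.

(a) Let $I_\nu$ be the ideal of $\{y_\nu=x\}$ on $Y\times Y^\mu$. Then
$\KK^{\otimes\mu}$ is the direct image on $Y$ of
$\bigotimes_\nu I_\nu^2\otimes L^{\boxtimes\mu}$, and the higher direct
images vanish. The bundle $\Lambda^\mu\KK$ is a summand of it.

(b) On $Y\times Y$ let $L_1,L_2$ be the two pullbacks of $L$. Our complex
consists of the global sections of a complex of sheaves $\mathcal S$, the
antisymmetric part of
\begin{equation}\label{4.3}
\big((G\otimes A^a)\boxtimes(G'\otimes A^{a'})\big)\otimes
[V\otimes\OO_{Y\times Y}\to L_1\oplus L_2]^{\otimes\mu}.
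\end{equation}
On $Y\times Y\times Y^\mu$, with points $(x,x',y)$, take the tensor product
over $\nu$ of the complexes
$[\OO_{Y^{\mu+2}}\to\OO_{\{y_\nu=x\}}\oplus\OO_{\{y_\nu=x'\}}]$.
It does not depend on $a,a',d$, and \eqref{4.3} is the direct image of a
twist of it. After this twist its terms, cycles, boundaries and homology
sheaves have neither higher direct images nor higher cohomology.
Therefore taking homology commutes with taking global sections for
\eqref{4.3}, and so for its summand $\mathcal S$.

Off the diagonal, $V\to L_1\oplus L_2$ is onto, and $\mathcal S$ has homology
only in degree $\mu$. Near a point of the diagonal, trivialize $L$ by some
$v_0\in V$ and cancel $v_0$ against its image. What remains of
$\mathcal S$ is the part in degrees $\leq\mu$ of the Koszul complex of the
functions $v(x)-v(x')$, $v\in V/\C v_0$. They generate the ideal of the
diagonal. After a change of basis they consist of a regular sequence of
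length $n$ and of zeros, and along the diagonal the zeros span $\KK$. So
the homology sheaf in degree $i<\mu$ is $\Lambda^i\KK$, twisted as stated.

For $i=\mu=0$ the map is restriction to the diagonal. For $i=\mu=1$ it is
induced by the surjection from the ideal of $\{y=x\}\cup\{y=x'\}$ onto the
square of the ideal of $\{y=x\}$ in $\{x=x'\}$. Both are onto by Serre
vanishing.
\hfill $\qed$

\bigskip
{\it Proof of theorem \ref{t4.1}.}
Put $h_0=1$ for $w\leq0$ and $h_0=0$ for $w=1$. We show:
\begin{equation}\label{4.4}
\gr_w\alpha\mbox{ is bijective on }H^h\mbox{ for }h\leq h_0
\mbox{ and injective on }H^{h_0+1}.
\end{equation}
The theorem follows, since the filtration on the cone of $F_0\alpha$ is
complete.

For $w<-n-2$ the source has no cohomology in degrees $\leq2$. The target
has none in degrees $\leq1$, by the bounds on $\gr P$ and $\gr Q$ before
lemma \ref{t3.2}. So only finitely many $w$ remain. Fix one of them and put
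$r=1-w$. Part (I) below dualizes $\gr_w\alpha$, part (II) computes the side
of the operators, and part (III) compares the two sides.

{\bf Part (I)}. Consider the operators on $\Omega_M^\bullet\otimes\CC$
\begin{equation}\label{4.5}
u\;\iota_I\,\LL^\kappa\,\eta_J\,\ddd t_{J'},\qquad
u\in L^k,\ k\in\Z,\quad k+|I|+|\kappa|\leq1 .
\end{equation}
Those of weight $w$ span a sheaf $\EE$. In weight $w$ the inequality is
equivalent to $|\kappa|+|J|+|J'|\leq r$, so $\EE$ is a vector bundle for
left multiplication by functions. The formula
$\LL_{g\sigma}=g\LL_\sigma+\ddd g\wedge\iota_\sigma$ shows that it does not
depend on the frame. Commutators lower $k+|I|+|\kappa|$ by at least one,
so $\EE$ is stable under $[\ddd f_{\eps t}\wedge+\,\theta,\ \cdot\ ]$.
The operators with $k\geq0$ span $\GG_w$.

The complex $\EE$ is acyclic. Indeed, by \eqref{3.2} there is locally a
$\sigma$ for which $\sigma(f_{\eps t})$ is invertible, and left
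multiplication by $\sigma(f_{\eps t})^{-1}\iota_\sigma$ is a contracting
homotopy. The complex $\gr\CC$ is acyclic too. The terms of
$\EE^-=\EE/\GG_w$ are filtered by fixed bundles twisted by negative powers
of $L$, so they have only $H^n$. Hence, up to a shift by $n+1$, the map
$\gr_w\alpha$ is equivalent to
\[
H^n(Y,\EE^-)\to\big(\Lambda^\bullet V^*\otimes
\Hom(\gr P,H^n(Y,\gr\CC_{<0}))\big)_w .
\]
This is a map of bounded complexes of finite free $\OO$-modules. Let
$\Phi$ be its transpose. By Serre duality the target of $\Phi$ is
$H^0(Y,K_Y\otimes(\EE^-)^\vee)$, and its source is the sum of the modules
\begin{equation}\label{4.6}
\Lambda^iV\otimes H^0(A^{j+kd}\otimes\Lambda^{n+1-b}\Sigma^\vee)
\otimes H^0(A^{j'+k'd}\otimes\Lambda^{n+1-b'}\Sigma^\vee)
\end{equation}
with $k,k'\geq0$ and $k+k'+b+b'+i=\ell-w$.

Put $q=b+b'$. The summand \eqref{4.6} has homological degree $h=q+i$. It is
paired with the operators which contain $i$ factors $\ddd t$ and lower the
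degree of forms on $\hat Y$ by $n+1-q$. Their coefficients lie in
$L^{h+w-n-1}$. So $\EE^-$ is the part $h\leq n-w$ of $\EE$.

For \eqref{4.4} it suffices that $\Phi$ is bijective on homology in degrees
$\leq h_0$ and surjective in degree $h_0+1$. Both sides are double
complexes, in which $\ddd f_{\eps t}$ changes $q$ and $\theta$ changes $i$.
So it is enough to prove this for the differential coming from $\theta$
alone. From now on only this differential is used.

{\bf Part (II)}. Let $\Cl_q$ be the bundle of endomorphisms of
$\Lambda^\bullet\Sigma^\vee$ which lower the degree by $n+1-q$. Let
$\Cl_q^e$ be the subbundle spanned by the $\iota_I\eta_J$ with $|J|\leq e$.
It is zero for $e<0$. Since $|I|\leq n+1$, it is all of $\Cl_q$ for
$e\geq q$.

Filter $\EE^-$ by $e=|\kappa|+|J'|$. For fixed $q$ and $e$ the graded piece
of the target of $\Phi$ consists of the global sections of
\[
K_Y\otimes(\Cl_q^{r-e})^\vee\otimes L^{n+1-w-q-e}\otimes
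\Lambda^iV\otimes S^{e-i}(\Sigma^\vee\otimes L),\qquad i\leq n-w-q,
\]
with the Koszul differential of $V\to\Sigma^\vee\otimes L$. Filter this
further by the subbundle $\KK\subset V\otimes\OO_Y$. The $m$-th piece is
\[
K_Y\otimes(\Cl_q^{r-e})^\vee\otimes\Lambda^m\KK\otimes L^{n+1-w-q-m}
\]
tensored with the truncated Koszul complex
$\Lambda^{i-m}\Sigma^\vee\otimes S^{e-i}\Sigma^\vee$. The exponent of $L$ is
positive. Below the truncation this Koszul complex is exact unless $m=e$,
and its cycles are bundles independent of $d$. By lemma \ref{t4.2} (a) the
exactness persists for global sections.

Thus in degrees $h<n-w$ only $e=i$ contributes. Dually, the cohomology of
the graded pieces in this range is represented by the operators
\eqref{4.5} with $\kappa=0$. They commute with $\theta$, so the spectral
sequence of the filtration has no differentials in this range. Therefore,
for $h=q+i<n-w$, evaluation on these operators identifies the homology of
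the target of $\Phi$ with
\begin{equation}\label{4.7}
H^0\big(Y,\ \Lambda^i\KK\otimes K_Y\otimes(\Cl_q^{r-i})^\vee\otimes
L^{n+1-w-h}\big).
\end{equation}
As $n\geq3$, this range contains all $h\leq h_0+1$.

{\bf Part (III)}. For fixed $b,b'$, the modules \eqref{4.6} form the complex
of lemma \ref{t4.2} (b) with $\mu=\ell-w-q$. One has
\[
\bigoplus_{b+b'=q}\Lambda^{n+1-b}\Sigma^\vee\otimes
\Lambda^{n+1-b'}\Sigma^\vee=K_Y\otimes\Cl_q^\vee,\qquad
j+j'=(n+1-\ell)d .
\]
The operators with $\kappa=0$ involve no derivatives. So on homology
$\Phi$ is the multiplication map of lemma \ref{t4.2} (b), followed by the
map to \eqref{4.7} induced by $\Cl_q^\vee\to(\Cl_q^{r-i})^\vee$. The second
map is onto by lemma \ref{t4.2} (a), and it is bijective for $h\leq r$. The
first is bijective for $h<\ell-w$.

Since $\ell\geq2$, both maps are bijective for $h\leq h_0$. Let $h=h_0+1$.
If $h<\ell-w$, the composite is onto. Otherwise $\ell=2$ and $r=h_0\leq1$,
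and $i=\mu$. Then either $i>r$ and \eqref{4.7} vanishes, or $i=\mu\leq1$
and the first map is onto. This proves \eqref{4.4}.
\hfill $\qed$

\section{Infinitesimal deformations}\label{s5}

\noindent
Theorem \ref{t4.1} moves the deformation problem to $Y$, where it can be
solved explicitly. Write $\vartheta=\theta+\vartheta_1+\cdots$ for the
Taylor expansion of the form \eqref{2.1} of the geometric variation on
$M$. The term $\vartheta_1$ is a cocycle of degree $\rho=1$ in
$F_0\RR(H^\flat,H^\flat)$.

\begin{theorem}\label{t5.1}
Let $j,j'\geq d_0$, and let $X$ be smooth.

(a) Cup product maps $H^1(Y,\TT_Y(-\log X))$ isomorphically onto the
centralizer of $\theta(V)$ in $\End_1$.

(b) For the geometric variation $H$ on $M$, the space $\Def(H)$ has finite
dimension. If (C) holds, it embeds into $H^1(Y,\C)$.

(c) $\Def(H^\flat)_\rho=0$ for $\rho\geq n+2$. If (C) holds, this is true
for all $\rho\geq2$.

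(d) If (C) holds, $b_1(Y)=0$ and $X$ is general, then $\Def(H^\flat)_1$ has
dimension one and is spanned by $\vartheta_1$.
\end{theorem}

Part (a) contains local Torelli and maximality; for hypersurfaces compare
\cite{Gr1}\cite{CD}\cite{Ca}.

\bigskip
{\it Proof.}
(a) The module $H^0\gr_1\RR(P,Q)$ consists of the maps
$H^0\gr P\to H^0\gr Q$ of weight one which commute with the Higgs fields.
So $H^0\gr_1\RR(H,H)$ injects into it. By theorem \ref{t4.1} and
\eqref{4.2}, each of its elements is $\alpha(\xi)$ for a unique
$\xi\in H^1(Y,\TT_Y(-\log X))$. On the subcomplex used in lemma
\ref{t3.2}, $\xi$ acts up to sign by cup product and contraction. This is
compatible with the residue, so $\alpha(\xi)=\pm i\,\xi\,p$. Hence
\begin{equation}\label{5.1}
H^1(Y,\TT_Y(-\log X))\cong H^0\gr_1\RR(H,H)\cong H^0\gr_1\RR(P,Q)
\end{equation}
over $\OO$, for both values of $\eps$. The case $\eps=0$ gives (a).

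By \eqref{5.1}, the kernel of $\Def(H)\to\Def(P,Q)$ is a quotient of the
kernel in lemma \ref{t3.3}. Theorem \ref{t4.1} and the sequence
$0\to F_0\GG\to\GG\to\GG_1\to0$ give an injection
\begin{equation}\label{5.2}
\Def(P,Q)\hookrightarrow\HH^1(Y,\GG).
\end{equation}
It remains to compute the right hand side.

(b) Let $\eps=1$. The summand $\Omega$ of $\GG$ is a direct factor as a
complex. Its complement is an extension of $\Der$ by $\Omega\otimes L$,
both with the differential induced by the exterior derivative on
$\hat Y\times M$. The first is acyclic because $[\ddd,\iota_\nu]=\LL_\nu$.
The second is acyclic by Cartan's formula for the Euler field, which acts
on it by $d\neq0$. So
\[
\HH^1(Y,\GG)=\HH^1(Y,\Omega)=H^1(\hat Y,\C)=H^1(Y,\C).
\]

(c) Let $\eps=0$. Let $\hh=\bigoplus\hh_w$ be the quotient of $\GG$ by all
$t_\alpha$ and $\ddd t_\alpha$, with the differential
$[\ddd f\wedge,\ \cdot\ ]$. Conjugation by $\exp(\sum t_\alpha v_\alpha)$
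preserves $\GG$ and removes $\theta$ from the differential. So
$\GG\cong\hh\otimes\Omega_M^\bullet$, and $\GG\to\hh$ is a
quasi-isomorphism. The part of degree $\rho$ in $\HH^1(Y,\GG)$ is therefore
$\HH^1(Y,\hh_{-\rho})$. It vanishes for $\rho\geq2$, since $\hh_{-\rho}$
lies in degrees $\geq\rho$.

(d) The extension class of \eqref{3.1} is a nonzero multiple of $c_1(A)$.
So $b_1(Y)=0$ implies $H^0(\Sigma^\vee)=0$. Let $\Delta$ be the space of
global invariant derivations of degree one of the forms on $\hat Y$. It has
finite dimension, it does not depend on $d$, and
\[
\HH^1(Y,\hh_{-1})=\{\delta\in\Delta\ |\ \delta(\ddd f)=0\}.
\]
This space contains $\ddd$. We claim that it is $\C\,\ddd$ for general $f$.

Suppose first that $\delta(\ddd v)=0$ for all local sections $v$ of $L$.
On functions $\delta=\beta\circ\ddd$ for some $\beta\in\End(\Sigma^\vee)$.
The symbol of the second order operator $v\mapsto\delta(\ddd v)$ gives
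$\beta(\eta)\wedge\eta=0$ for all $\eta\in\Omega_Y^1$. So $\beta$ is a
constant $\lambda$ on $\Omega_Y^1$. By \eqref{3.1}, $\beta-\lambda$ is a
section of $\Sigma^\vee$, hence zero. Now $\delta-\lambda\ddd$ is linear
over the functions and kills all $\ddd v$, so it vanishes.

Thus for $\delta\notin\C\,\ddd$ the operator $v\mapsto\delta(\ddd v)$ is
nonzero. For large $d$, the space $V$ separates $2$-jets at any
$\dim\Delta$ points. Then the kernel of this operator in $V$ has
codimension at least $\dim\Delta$. The union of these kernels over
${\mathbb P}(\Delta/\C\,\ddd)$ is a proper closed subset of $V$. The claim
follows, and $\dim\Def(H^\flat)_1\leq1$.

Finally we show that $\vartheta_1$ has a nonzero class. Let $\eps$ be a
variable. Take the Rees modules $\bigoplus\eps^wF_w$ of the geometric $P$
and $H$, and substitute $\eps t$ for $t$. For $P$ this gives exactly the
operators \eqref{3.3}. For $H$ it gives the connection
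$\ddd_M+\theta+\eps\vartheta_1+\cdots$. The map $p$ extends to these
families. Differentiating at $\eps=0$ shows that $\vartheta_1p$ and
$p\,\delta_0$ are cohomologous in $F_0\RR(P,H^\flat)$, where
\[
\delta_0=\ddd+\sum t_\alpha\,\ddd v_\alpha\wedge\ \in\ \Gamma(Y,F_0\GG).
\]
So $i\vartheta_1p$ is cohomologous to $\alpha(\delta_0)$. Its image under
\eqref{5.2} is $\ddd\neq0$.
\hfill $\qed$

\section{Proof of the reconstruction theorem}\label{s6}

\noindent
Now the Kuranishi space of $(Y,X)$ is smooth. The derivative of the period
map is the cup product. So by theorem \ref{t5.1} (a) the period map is an
embedding, and $T$ is the centralizer of $\theta(V)$ in $\End_1$.

In the next two lemmas $Z_1$ is any horizontal germ with tangent space
$T$. The first follows the uniqueness argument in \cite[Lemma 2.9]{HM},
with theorem \ref{t5.1} (a) in the place of the generation condition. Let
$y=(y_1,\dots,y_l)$ be coordinates on $\C^l$.

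\begin{lemma}\label{t6.1}
Let $\varphi':(M\times\C^l,0)\to\check D$ be horizontal. Suppose that its
restriction to $M\times\{0\}$ has derivative $\theta$ at $0$ and has values
in $Z_1$.

(a) Then $\varphi'$ has values in $Z_1$.

(b) An infinitesimal deformation of $\varphi'$ which is tangent to $Z_1$
along $M\times\{0\}$ is tangent to $Z_1$ everywhere.
\end{lemma}

{\it Proof.}
At a point of $M\times\{0\}$, the centralizer in $\End_1$ of the
$t$-components of the Higgs field contains the tangent space of $Z_1$. The
two coincide at $0$, hence nearby by semicontinuity.

(a) Suppose that $\varphi'$ agrees modulo $(y)^k$, $k\geq1$, with a map
$\varphi$ to $Z_1$. In the notation \eqref{2.1}, the matrix $u=N^{-1}N'$
satisfies
\begin{equation}\label{6.1}
\ddd u=u\vartheta'-\vartheta u .
\end{equation}
Let $s$ be the part of degree $k$ in $y$ of $u-1$. The $\ddd y$-components
of \eqref{6.1} show that $s$ has values in $\End_1$. The
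$\ddd t$-components of weight two show that $s$ commutes with the Higgs
field along $M\times\{0\}$. So $s$ is tangent to $Z_1$. Correcting
$\varphi$ inside $Z_1$ gives agreement modulo $(y)^{k+1}$. By induction the
equations of $Z_1$ vanish on $\varphi'$.

(b) Subtract a tangent field, so that the deformation vanishes modulo
$(y)^k$ with $k\geq1$. Its leading term satisfies the same two conditions
as $s$ in (a), and the same induction applies.
\hfill $\qed$

\bigskip
The second lemma is an order by order normalization against a flat model,
of the kind used in \cite{Ro} for homogeneous variations.

\begin{lemma}\label{t6.2}
Let $\varphi:(M,0)\to Z_1$ and $\varphi':(M,0)\to\check D$ be horizontal
maps with derivative $\theta$ at $0$ and with the same $r$-jet, $r\geq1$.
Then $\vartheta_r'-\vartheta_r$ defines a class in $\Def(H^\flat)_r$.
If it vanishes, there are $x\in\End_{-r}$ and a map
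$\widetilde\varphi:(M,0)\to Z_1$ with the $r$-jet of $\varphi$ such that
$\exp(x)\widetilde\varphi$ and $\varphi'$ have the same $(r+1)$-jet.
\end{lemma}

{\it Proof.}
Expand all matrices by the degree $\rho$. Put $\theta(t)=\sum t_\alpha
\theta(v_\alpha)$. Then $N=e^{\theta(t)}$ up to terms with $\rho\geq1$, and
$\vartheta'-\vartheta$ starts in degree $\rho=r$.

A flat section of $\End(H^\flat)$ which vanishes at $0$ is zero. So
\eqref{6.1} shows that $u=N^{-1}N'=1+s+\cdots$, where $s$ has degree
$\rho=r$ and
\[
\ddd s+[\theta,s]=\vartheta_r'-\vartheta_r .
\]
Thus $s$ is an infinitesimal deformation of $H^\flat$ with the stated
class. If the class vanishes, then
\[
s\equiv e^{-\theta(t)}xe^{\theta(t)}+\xi(t)\mod F_0
\]
for some $x\in\End_{-r}$ and some homogeneous polynomial $\xi$ of degree
$r+1$ with values in $T$.

Put $\widetilde\varphi=\varphi+\xi$ in coordinates on $Z_1$. Up to terms
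with $\rho>r$, this multiplies $N$ on the right by $1+\xi$. Applying
$\exp(x)$ multiplies it by $1$ plus the part of positive weight of
$e^{-\theta(t)}xe^{\theta(t)}$. So the new $u-1$ has only terms with
$\rho\geq r+1$. They have positive weight, hence order at least $r+2$
in $t$.
\hfill $\qed$

\bigskip
{\it Proof of theorem \ref{t2.3}.}
Let $\varphi:(M,0)\to Z$ be the period map of the linear system.

(a) Let $Z'$ have the same $r$-jet as $Z$, where $r=n+2$, or $r=2$ if (C)
holds. Choose a map $\varphi':(M,0)\to Z'$ with the $r$-jet of $\varphi$. By
theorem \ref{t5.1} (c), lemma \ref{t6.2} applies in the orders
$r,r+1,\dots$ successively; after each step we replace $\varphi'$ by
$\exp(-x)\varphi'$. Since $\End_{-k}=0$ for $k>\ell$, only finitely many of
these translations are nontrivial, and none if $r=n+2$. Let $g$ be their
product.

The equations of $Z$ vanish on $g^{-1}\varphi'$ to all orders, so
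$g^{-1}\varphi'$ has values in $Z$. Extend $\varphi'$ to a submersion
$(M\times\C^l,0)\to Z'$. Lemma \ref{t6.1} (a) gives $g^{-1}Z'\subset Z$. The
dimensions agree, so $Z'=gZ$.

(b) Pull a horizontal first order deformation of $Z$ back by $\varphi$.
This gives a class in $\Def(H)$. Suppose that it vanishes. After
subtracting an element of $\End(H_0)$, the pullback commutes with the Higgs
field and has weight one, so it is tangent to $Z$. Extend $\varphi$ to a
submersion onto $Z$ and apply lemma \ref{t6.1} (b). The deformation is then
tangent to $Z$, that is, trivial. So the space in question embeds into
$\Def(H)$, and theorem \ref{t5.1} (b) applies.

(c) For $\lambda\neq0$ let $g_\lambda$ act on $E_w$ by $\lambda^{-w}$. Put
$Z_\lambda=g_\lambda Z$ and $\varphi_\lambda(t)=g_\lambda\varphi(\lambda t)$.
For $\lambda=0$ take the nilpotent orbit $Z_0$ and
$\varphi_0(t)=e^{\theta(t)}F_\bullet$. Every $Z_\lambda$ has the tangent
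space $T$, and the form \eqref{2.1} of $\varphi_\lambda$ is
$\theta+\lambda\vartheta_1+\cdots$.

Let $Z'$ be a horizontal germ with tangent space $T$. Choose
$\varphi':(M,0)\to Z'$ with derivative $\theta$. By theorem \ref{t5.1} (d),
$\vartheta_1'=\lambda\vartheta_1$ in $\Def(H^\flat)_1$ for some
$\lambda\in\C$. So lemma \ref{t6.2} applies with $r=1$ to $\varphi_\lambda$
and $\varphi'$. From the order $r=2$ on, the argument of (a) applies with
$Z_\lambda$ in the place of $Z$. Hence $Z'$ is a translate of $Z_\lambda$.
For $\lambda\neq0$ it is a translate of $Z$, and for $\lambda=0$ it is a
translate of the nilpotent orbit.
\hfill $\qed$

\begin{thebibliography}{CGGH}

\bibitem[Al]{Al} E. Allaud: Nongenericity of variations of Hodge structure
for hypersurfaces of high degree. Duke Math. J. {\bf 129} (2005), 201--217.

\bibitem[Ca]{Ca} J. Carlson: Hypersurface variations are maximal, II.
Trans. Amer. Math. Soc. {\bf 323} (1991), 177--196.

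\bibitem[CD]{CD} J. Carlson, R. Donagi: Hypersurface variations are
maximal, I. Invent. Math. {\bf 89} (1987), 371--374.

\bibitem[CGGH]{CGGH} J. Carlson, M. Green, P. Griffiths, J. Harris:
Infinitesimal variations of Hodge structure, I. Compositio Math. {\bf 50}
(1983), 109--205.

\bibitem[CT]{CT} J. Carlson, D. Toledo: Generic integral manifolds for
weight two period domains. Trans. Amer. Math. Soc. {\bf 356} (2004),
2241--2249.

\bibitem[De]{De} P. Deligne: Th\'eorie de Hodge, II. Publ. Math. IHES
{\bf 40} (1971), 5--57.

\bibitem[DSS]{DSS} C. Ding, F. Si, R. Sun: On the global rigidity of period
maps for certain families of varieties. arXiv:2611.36202.

\bibitem[Do]{Do} R. Donagi: Generic Torelli for projective hypersurfaces.
Compositio Math. {\bf 50} (1983), 325--353.

\bibitem[Du]{Du} B. Dubrovin: Geometry of 2D topological field theories.
In: Integrable systems and quantum groups. Lecture Notes in Math. 1620,
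Springer 1996, 120--348.

\bibitem[EV]{EV} H. Esnault, E. Viehweg: Lectures on vanishing theorems.
DMV Seminar 20, Birkh\"auser 1992.

\bibitem[Gr1]{Gr1} M. Green: The period map for hypersurface sections of
high degree of an arbitrary variety. Compositio Math. {\bf 55} (1985),
135--156.

\bibitem[Gr2]{Gr2} M. Green: Koszul cohomology and the geometry of
projective varieties, II. J. Differential Geom. {\bf 20} (1984), 279--289.

\bibitem[Gri]{Gri} P. Griffiths: On the periods of certain rational
integrals, I, II. Ann. of Math. {\bf 90} (1969), 460--541.

\bibitem[HM]{HM} C. Hertling, Yu. Manin: Unfoldings of meromorphic
connections and a construction of Frobenius manifolds. In: Frobenius
manifolds. Aspects Math. E36, Vieweg 2004, 113--144.

\bibitem[La]{La} R. Lazarsfeld: Positivity in algebraic geometry, I.
Springer 2004.

\bibitem[Ma]{Ma} R. Mayer: Coupled contact systems and rigidity of maximal
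dimensional variations of Hodge structure. Trans. Amer. Math. Soc.
{\bf 352} (2000), 2121--2144.

\bibitem[No]{No} M. Nori: Algebraic cycles and Hodge theoretic
connectivity. Invent. Math. {\bf 111} (1993), 349--373.

\bibitem[Ro]{Ro} C. Robles: Characterization of Calabi--Yau variations of
Hodge structure over tube domains by characteristic forms.
arXiv:1706.00113.

\bibitem[V1]{V1} C. Voisin: Hodge theory and complex algebraic geometry,
II. Cambridge University Press 2003.

\bibitem[V2]{V2} C. Voisin: Schiffer variations and the generic Torelli
theorem for hypersurfaces. arXiv:2004.09310.

\end{thebibliography}

\end{document}
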